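\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Duffin-Schaeffer theorem for sets of adeles]
{The Duffin-Schaeffer theorem for arbitrary sets of adeles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that the Duffin-Schaeffer conjecture, proved by Koukoulopoulos and Maynard, is a special case of a law valid for arbitrary measurable sets. If $K$ is a global field and $E$ is any set of adeles of infinite measure, then almost every affine image $t(K+\alpha)$ of $K$ meets $E$ infinitely often, and the number of such points obeys an asymptotic formula with Schmidt's error term. In particular, given any distinct roots of unity and any radii with divergent sum, the arcs around almost every Galois conjugate of the sequence cover almost every point infinitely often. The proof is short and uses no GCD graphs, sieves or zero-one law. For the classical sets ${\mathcal E}_n$ it gives
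\[
\lambda\Big(\bigcup_{n=1}^{\infty}{\mathcal E}_n\Big)\geq\frac{\Psi}{(1+\sqrt{\Psi})^2},\qquad
\Psi=2\sum_{n=1}^{\infty}\frac{\psi(n)\varphi(n)}{n},
\]
an explicit form of an inequality conjectured by Li. Our variance estimate loses one logarithm, and we show that some loss is unavoidable: the variance of the classical counting function can be as large as $\Psi\log\log\Psi$.
\end{abstract}

\maketitle

\section{Introduction to the Duffin-Schaeffer problem}

The following notation is fixed once and for all:
\begin{itemize}
\item $p$ is a prime, $\varphi$ is Euler's function and $\mu$ is the M\"obius function;
\item $\lambda$ is Lebesgue measure on $\R/\Z$, $\|\cdot\|$ is the distance to the nearest integer, and $B(x,r)=\{\alpha\in\R/\Z:\|\alpha-x\|<r\}$;
\item $G=\widehat{\Z}^{\times}=\varprojlim(\Z/n\Z)^{\times}$ carries its Haar probability measure and acts on $\Q/\Z$ by multiplication;
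\item $\E$ and $\Var$ stand for expectation and variance;
\item $\ll$, $\gg$ and $\asymp$ have their usual meanings.
\end{itemize}
We pass in turn from the classical problem to arbitrary sets of fractions, and then to arbitrary sets of adeles, where the main result (Theorem \ref{main}) is stated.

\subsection{Duffin-Schaeffer conjecture}
Given $\psi:\N\to[0,\infty)$, put
\[
{\mathcal E}_n={\mathcal E}_n(\psi)=\bigcup_{\substack{1\leq a\leq n\\(a,n)=1}}B\Big(\frac an,\frac{\psi(n)}{n}\Big),\qquad
\Psi=2\sum_{n=1}^{\infty}\frac{\psi(n)\varphi(n)}{n}.
\]
Duffin and Schaeffer (\cite{DS}) conjectured that $\lambda(\limsup{\mathcal E}_n)=1$ whenever $\Psi=\infty$. Li (\cite[Conjecture 1.2, Theorem 1.3]{Li}) showed that this is equivalent to the existence of a universal constant $C>0$ such that
\begin{equation}\label{li}
\lambda\Big(\bigcup_{n=1}^{\infty}{\mathcal E}_n\Big)\geq C\min\{\Psi/2,1\}.
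\end{equation}
He found similar equivalences over the $p$-adic numbers and over formal Laurent series.

The conjecture was proved by Koukoulopoulos and Maynard (\cite{KM}) by means of GCD graphs. Aistleitner, Borda and Hauke (\cite{ABH}) obtained an asymptotic formula for the number of solutions. Hauke, Vazquez Saez and Walker (\cite{HVW}) simplified the argument and improved the error term. Koukoulopoulos, Maynard and Yang (\cite{KMY}) bounded the error by the $(\frac12+\epsilon)$-th power of the main term.

\subsection{Arbitrary sets of fractions}
In these works all reduced fractions with the same denominator receive the same radius. Without some such restriction the conclusion is false, since the fractions used might all lie in a short arc. The restriction says precisely that the family of arcs is invariant under $G$, which is the Galois group of the field generated by all roots of unity. We show that invariance can be dropped altogether, provided that one applies a generic element of $G$.

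\begin{theorem}\label{union}
Let $r:\Q/\Z\to[0,\infty)$ be any function such that $\Psi=2\sum_xr(x)$ is positive and finite, and let
\[
h=\int_G\lambda\Big(\bigcup_{x\in\Q/\Z}B(ux,r(x))\Big)\,du.
\]
Then
\begin{equation}\label{hs}
h^s+(h/\Psi)^{1-s}\geq1\qquad(0<s<1).
\end{equation}
In particular $h\geq\Psi/(1+\sqrt{\Psi})^2$, and $1-h\leq e(\log\Psi)/\Psi$ if $\Psi>e$.
\end{theorem}

For $r(a/n)=\psi(n)/n$ the union does not depend on $u$, and we obtain (\ref{li}) with $C=\frac13$. There is also an asymptotic formula.

\begin{theorem}\label{fractions}
Let $x_1,x_2,\ldots$ be distinct points of $\Q/\Z$, let $0<r_i\leq\frac12$, and suppose that $\Psi_n=2\sum_{i\leq n}r_i\to\infty$. Then for almost every $(u,\alpha)\in G\times\R/\Z$ and every $\epsilon>0$,
\[
\#\{i\leq n:\|\alpha-ux_i\|<r_i\}=\Psi_n+O\big(\Psi_n^{1/2}(\log\Psi_n)^{3+\epsilon}\big)\qquad(n\to\infty).
\]
\end{theorem}

The invariant case sharpens the asymptotic formula of \cite{KMY}. Restricted and random numerators have been studied before (see \cite[Chapter 6]{Harman} and \cite{KR}). Here the numerators are arbitrary, and the only random object is one automorphism applied to all of them at once.

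\subsection{Arbitrary sets of adeles}
Let $K$ be a global field, that is, a number field or the function field of a curve over a finite field. Let $\A$ be its ring of adeles, $\A^{\times}$ its group of ideles and $|\cdot|$ the idele norm. We normalize the Haar measure $\vol$ on $\A$ so that $\A/K$ has volume one. The sets $t(K+\alpha)$ with $t\in\A^{\times}$ and $\alpha\in\A$ are the affine lattices of dimension one over $\A$.

\begin{theorem}\label{main}
Let $E\subset\A$ be measurable. For almost every $(t,\alpha)\in\A^{\times}\times\A$, the set $E\cap t(K+\alpha)$ is finite if $\vol(E)<\infty$ and infinite if $\vol(E)=\infty$.

Moreover, let $E_1\subset E_2\subset\cdots$ be measurable sets with finite volumes $V_n\to\infty$. Then for almost every $(t,\alpha)$ and every $\epsilon>0$,
\[
\#\big(E_n\cap t(K+\alpha)\big)=\frac{V_n}{|t|}+O\big(V_n^{1/2}(\log V_n)^{2+\epsilon}\big)\qquad(n\to\infty).
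\]
\end{theorem}

To see what this says about local fields, let $S$ be a non-empty finite set of places containing the archimedean ones. Put $K_S=\prod_{v\in S}K_v$, with Haar measure $\lambda_S$, and let ${\mathcal O}_S$ be the ring of $S$-integers. The denominator of $x\in K$ is the ideal $\mathfrak d(x)=\{a\in{\mathcal O}_S:ax\in{\mathcal O}_S\}$. We write $\varphi(\q)=\#({\mathcal O}_S/\q)^{\times}$, with $\varphi({\mathcal O}_S)=1$. Call a set $B\subset K_S$ \emph{star-shaped} if $tB\subset B$ for every $t\in K_S^{\times}$ with $\max_{v\in S}|t_v|_v\leq1$.

\begin{corollary}\label{local}
For each non-zero ideal $\q$ of ${\mathcal O}_S$ let $B_{\q}\subset K_S$ be measurable, and suppose that $\sum_{\q}\varphi(\q)\lambda_S(B_{\q})=\infty$. Then for almost every $t\in K_S^{\times}$ and almost every $\alpha\in K_S$ there are infinitely many $x\in K$ with
\[
\alpha-x\in tB_{\mathfrak d(x)}.
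\]
If all the $B_{\q}$ are star-shaped, then one may take $t=1$.
\end{corollary}

The star-shaped case contains the theorem of \cite{KM} ($K=\Q$, $S=\{\infty\}$) and Haynes' $p$-adic conjecture (\cite{Haynes}), proved in \cite{KL} ($K=\Q$, $S=\{\infty,p\}$). It also contains the one-dimensional Duffin-Schaeffer conjecture for formal Laurent series (\cite{IN,Li}), and Palmer's theorem for number fields (\cite{Palmer}) without its two side conditions.

For general targets the dilation $t$ cannot be omitted. Indeed, Hauke-Treuer, Maynard and Pollington (\cite{HMP}) and He and Liao (\cite{HL}) showed that the conclusion can fail for $t=1$ when $K=\Q$ and $B_n$ is an interval centered at $1/n$. By Corollary \ref{local}, every such counterexample is destroyed by almost every dilation.

\subsection{Quasi-independence on average method}
For $f\in L^1(\A)$ put
\[
\Theta_f(t,\alpha)=\sum_{x\in K}f(t(x+\alpha)),\qquad
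V_f(t)=\int_{\A/K}\Big|\Theta_f(t,\alpha)-\frac1{|t|}\int_{\A}f\Big|^2d\alpha.
\]
Theorems \ref{fractions} and \ref{main} follow from one variance estimate.

\begin{theorem}\label{variance}
Let $\Omega\subset\A^{\times}$ be compact. For every non-zero real $f\in L^1(\A)\cap L^2(\A)$,
\begin{equation}\label{var}
\int_{\Omega}V_f(t)\,d^{\times}t\ll_{K,\Omega}\|f\|_2^2\,\log\Big(2+\frac{\|f\|_1^2}{\|f\|_2^2}\Big).
\end{equation}
\end{theorem}

In dimensions at least two, counting theorems for arbitrary sets go back to Rogers and Schmidt (\cite{Rogers,Schmidt}; see \cite{Kim} for the adeles). For random affine unimodular lattices the variance is then exactly $\|f\|_2^2$ (see \cite{Athreya}), because $SL_d(\R)$ is transitive on non-zero vectors. Nothing of this kind is available in dimension one. In fact the logarithm in (\ref{var}) is best possible (Section \ref{signed}), and some loss occurs even for the classical sets.

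\begin{theorem}\label{lower}
There are finitely supported functions $\psi:\N\to[0,\frac12]$, with $\Psi$ arbitrarily large, such that
\[
\Var\Big(\sum_n\one_{{\mathcal E}_n(t\psi)}\Big)\gg\Psi\log\log\Psi\qquad(\tfrac12\leq t\leq1),
\]
where the variance is taken with respect to $\lambda$ and the implied constant is absolute.
\end{theorem}

Thus the variance bound $O_{\epsilon}(\Psi^{1+\epsilon})$ of \cite[Theorem 2]{KMY} cannot be improved to $O(\Psi)$.

The idea behind the upper bounds is the following. Dilate all radii by a common factor, and integrate the covariance of two arcs over all dilations against a suitable power. After averaging over $G$, the integral is non-positive for every pair of arcs; this reflects the inequality $\zeta(s)<0$ for $0<s<1$. On the other hand, the total covariance cannot be very negative at any one dilation, since overlaps and variances are non-negative. So there is little room for it to be positive.

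Averaging over dilations of $\psi$ was introduced by Beresnevich, Harman, Haynes and Velani (\cite{BHHV}) and refined in \cite{Li,ALMTZ}, where it leads to results with extra divergence. Combining the sign of a zeta function with the positivity of a theta series goes back to the class number bounds of Hecke and Siegel (\cite{Siegel}); Bourgain, Clozel and Kahane (\cite{BCK}) use the sign of $\zeta_K$ for an uncertainty principle on the adeles. Lemma \ref{sign} below is also a Riesz energy analogue of the discriminant inequality behind the equidistribution of Galois orbits (\cite{FRL}).

The rest of the paper is organized in the following way:
\begin{itemize}
\item Section \ref{prelim} collects known tools.
\item Section \ref{secunion} proves Theorem \ref{union}. Together with Lemma \ref{dilate}, it forms a complete elementary proof of the Duffin-Schaeffer conjecture.
\item Section \ref{secadele} proves Theorems \ref{variance} and \ref{main} and Corollary \ref{local}.
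\item Sections \ref{seccount} and \ref{seclower} prove Theorems \ref{fractions} and \ref{lower}, respectively.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Dilation of arcs}
The next lemma is Claim 3 of \cite[Section 3]{Li}.

\begin{lemma}\label{dilate}
For any finite family of arcs and any $c\geq1$,
\[
\lambda\Big(\bigcup_iB(x_i,cr_i)\Big)\leq c\,\lambda\Big(\bigcup_iB(x_i,r_i)\Big).
\]
\end{lemma}

\begin{proof}
We may assume that the union on the right is not the whole circle, so that each of its components lifts to a bounded interval. If one interval is contained in another, this remains true when each is dilated by $c$ about its own center. Hence the dilated components cover the union on the left.
\end{proof}

\subsection{Maximal inequality}
We need a standard variant of the Rademacher-Menshov inequality (compare \cite[Lemma 1.5]{Harman}).

\begin{lemma}\label{maximal}
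Let $Y_1,\ldots,Y_n\geq0$ and $0\leq\theta\leq c$ be random variables. Let $k\in\N$, and let $m_i\in[0,1]$ be numbers with $\sum_im_i\leq2^k$. Suppose that $M\geq1$ and that
\[
\E\Big|\sum_{i\in I}(Y_i-\theta m_i)\Big|^2\leq M\sum_{i\in I}m_i
\]
for every interval $I$ of indices. Then
\[
\E\max_{l\leq n}\Big|\sum_{i\leq l}(Y_i-\theta m_i)\Big|^2\ll_cMk^22^k.
\]
\end{lemma}

\begin{proof}
Put $n_0=0$, and for $1\leq j\leq2^k$ let $n_j$ be the largest $l\leq n$ with $\sum_{i\leq l}m_i\leq j$. For each $0\leq b\leq k$ the blocks $(n_{a2^b},n_{(a+1)2^b}]$, $0\leq a<2^{k-b}$, partition the indices. Each $(0,n_j]$ is a disjoint union of at most $k+1$ blocks. By the Cauchy-Schwarz inequality, the maximum restricted to the indices $n_j$ has expectation at most $M(k+1)^22^k$. Since $Y_i\geq0$ and $\sum_{n_j<i\leq n_{j+1}}m_i\leq2$, allowing the remaining indices increases the largest absolute value by at most $2c$.
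\end{proof}

\subsection{Adeles and zeta functions}\label{facts}
A \emph{test function} is a compactly supported function on $\A$ which is smooth in the archimedean variables and locally constant in the others. It has the form $\Phi_S\otimes\prod_{v\notin S}\one_{{\mathcal O}_v}$ for some finite set $S$ of places containing the archimedean ones. Let $q_v$ be the size of the residue field at a non-archimedean place $v$, and let $\zeta_K(s)=\prod_v(1-q_v^{-s})^{-1}$. We use the following facts from \cite{Tate} and \cite[Chapters IV and VII]{Weil}.
\begin{itemize}
\item F1: $K^{\times}$ is discrete in $\A^{\times}$, and the idele norm induces a map from $\A^{\times}/K^{\times}$ onto a group $\Gamma$ with compact fibers. Here $\Gamma=(0,\infty)$ for number fields, and $\Gamma=q^{\Z}$ with $q>1$ for function fields.
\item F2: For a test function $\Phi$, the sum $\sum_{x\in K^{\times}}\Phi(tx)$ is $O_{\Phi,m}(|t|^{-m})$ for every $m$ when $|t|\geq1$. By Poisson summation it is $|t|^{-1}\int\Phi+O_{\Phi}(1)$ when $|t|\leq1$.
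\item F3: $\zeta_K$ is meromorphic, has a simple pole with positive residue at $s=1$, and has no pole in $(0,1)$. It satisfies $\zeta_K(s)=g(s)\zeta_K(1-s)$ with $g>0$ on $(0,1)$.
\end{itemize}
By F3, $\zeta_K$ is negative just to the left of $1$, and so there is $s_K\in(0,\frac12]$ such that
\begin{equation}\label{neg}
\zeta_K(s)<0\qquad(0<s\leq s_K).
\end{equation}

On $\Gamma$ we let $d^{\times}\tau$ be $d\tau/\tau$ or counting measure, respectively. For a function $F$ on $\A^{\times}/K^{\times}$, let $\langle F\rangle(\tau)$ be its mean over the fiber $|t|=\tau$. We normalize $d^{\times}t$ so that $\int_{\A^{\times}/K^{\times}}F\,d^{\times}t=\int_{\Gamma}\langle F\rangle\,d^{\times}\tau$.

\section{Measure of the union}\label{secunion}

All the arithmetic needed in this section is contained in the following lemma.

\begin{lemma}\label{sign}
Let $w:\R\to[0,\infty)$ be even, compactly supported and non-increasing on $[0,\infty)$. For $L\in\N$ and $t>0$ put
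\[
D_L(t)=\sum_{\substack{j\in\Z\setminus\{0\}\\(j,L)=1}}w\Big(\frac{j}{Lt}\Big)-\varphi(L)\,t\int_{\R}w.
\]
For $0<s<1$ the integral $\int_0^{\infty}D_L(t)t^{-1-s}dt$ converges absolutely and is non-positive.
\end{lemma}

\begin{proof}
Comparing a monotone sum with its integral gives
\[
-\min\Big\{2w(0),\,t\int w\Big\}\leq D_1(t)\leq0,
\]
which settles the case $L=1$. By M\"obius inversion, $D_L(t)=\sum_{d|L}\mu(d)D_1(Lt/d)$. A change of variables in each term gives
\[
\int_0^{\infty}D_L(t)\frac{dt}{t^{1+s}}=L^s\prod_{p|L}(1-p^{-s})\int_0^{\infty}D_1(t)\frac{dt}{t^{1+s}}\leq0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{union}}
By monotone convergence we may assume that $r$ has finite support $X$. Put $\rho(x)=r(x)/\Psi$. For $t>0$ define, on the probability space $G\times\R/\Z$,
\[
N_t(u,\alpha)=\sum_{x\in X}\#\{y\in ux+\Z:|\alpha-y|<t\rho(x)\}.
\]
Then $\E N_t=t$. Let $h(t)$ be the probability that $N_t\geq1$, so that $h=h(\Psi)$, and let $P(t)=\E N_t(N_t-1)$.

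\medskip
\textsc{Claim 1}: For $0<s<1$ we have $\displaystyle\int_0^{\infty}\Big(\frac{P(t)}{t}-t\Big)\frac{dt}{t^{1+s}}\leq0$.

\textsc{Proof of Claim 1}: For $x,x'\in X$ let
\[
w_{x,x'}=\one_{(-\rho(x),\rho(x))}*\one_{(-\rho(x'),\rho(x'))}.
\]
These functions satisfy the hypotheses of Lemma \ref{sign}, and
\[
\sum_{x,x'\in X}\int w_{x,x'}=\Big(2\sum_{x\in X}\rho(x)\Big)^2=1.
\]
Since $u$ acts injectively, $N_t(N_t-1)$ counts ordered pairs of distinct real centers $y,y'$. Integrating over $\alpha$ and writing $z=y'-y$, we get
\[
P(t)=\sum_{x,x'\in X}\int_G\ \sum_{\substack{z\in u(x'-x)+\Z\\z\neq0}}t\,w_{x,x'}(z/t)\,du.
\]
If $x'-x$ has order $L$ in $\Q/\Z$, then $u(x'-x)$ is uniformly distributed on the $\varphi(L)$ elements of order $L$. Hence $P(t)/t-t$ is the sum over all pairs $(x,x')$ of $D_L(t)/\varphi(L)$, formed with $w=w_{x,x'}$. Now apply Lemma \ref{sign}.

\medskip
\textsc{Claim 2}: For $0<s<1$ we have
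\begin{equation}\label{hit}
\int_0^{\infty}\Big(\frac{t}{h(t)}-1-t\Big)\frac{dt}{t^{1+s}}\leq0.
\end{equation}

\textsc{Proof of Claim 2}: The Cauchy-Schwarz inequality gives
\[
t^2=(\E N_t)^2\leq h(t)\,\E N_t^2=h(t)(P(t)+t).
\]
Also $0<h(t)\leq\min\{t,1\}$. Therefore
\[
-\min\{t,1\}\leq\frac{t}{h(t)}-1-t\leq\frac{P(t)}{t}-t,
\]
and Claim 1 applies.

\medskip
\textsc{Proof of Theorem \ref{union}}: The function $h(t)$ is non-decreasing, and by Lemma \ref{dilate} the function $h(t)/t$ is non-increasing. Recall also that $h(t)\leq\min\{t,1\}$; in particular $h\leq\Psi\leq\Psi/h$. Consequently
\[
\frac{t}{h(t)}\geq H(t):=\begin{cases}
1&(0<t\leq h)\\
t/h&(h\leq t\leq\Psi)\\
\Psi/h&(\Psi\leq t\leq\Psi/h)\\
t&(t\geq\Psi/h).
\end{cases}
\]
The continuous piecewise linear function $g(t)=H(t)-1-t$ equals $-t$ near zero and $-1$ near infinity. Its derivative is $h^{-1}\one_{(h,\Psi)}-\one_{(0,\Psi/h)}$. By (\ref{hit}) and integration by parts,
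\begin{align*}
0&\geq s(1-s)\int_0^{\infty}g(t)\frac{dt}{t^{1+s}}=(1-s)\int_0^{\infty}g'(t)\frac{dt}{t^s}\\
&=\frac{\Psi^{1-s}-h^{1-s}}{h}-\Big(\frac{\Psi}{h}\Big)^{1-s}.
\end{align*}
Multiplying by $h\Psi^{s-1}$ gives (\ref{hs}). The choice $s=\frac12$ yields $h\geq\Psi/(1+\sqrt{\Psi})^2$. By concavity and (\ref{hs}) we also have $s(1-h)\leq1-h^s\leq\Psi^{s-1}$, and for $\Psi>e$ we take $s=1/\log\Psi$. \qed

\begin{remark}
Suppose that $\sum_xr(x)=\infty$. Discard any finite set of fractions, and apply Theorem \ref{union} to larger and larger finite subfamilies of the rest. It follows that almost every $(u,\alpha)$ satisfies $\alpha\in B(ux,r(x))$ for infinitely many $x$. For $r(a/n)=\psi(n)/n$ this is the Duffin-Schaeffer conjecture.
\end{remark}

\begin{remark}
Let $X$ consist of all reduced fractions whose denominators lie in an arbitrary non-empty finite set. Let $W=\#X$, and let $\delta_1,\ldots,\delta_W$ be the gaps between consecutive points of $X$. Then
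\begin{equation}\label{gaps}
\frac1W\sum_{i=1}^W(W\delta_i)^{2-s}\leq\frac3s\qquad(0<s<1).
\end{equation}
Indeed, for equal radii $1-h(t)=\sum_i\max\{\delta_i-t/W,0\}$. So the left side of (\ref{gaps}) equals $(1-s)(2-s)\int_0^{\infty}(1-h(t))t^{-s}dt$. The bracket in (\ref{hit}) is at least $-t$ for $t\leq1$, and at least $t(1-h(t))-1$ for $t\geq1$. Hence the last integral is at most $\frac1s+\frac2{1-s}$, which gives (\ref{gaps}). For a single denominator, bounds of this type are due to Hooley (\cite{Hooley}). The gap next to $0$ in the Farey sequence shows that no exponent larger than $2$ is admissible.
\end{remark}

\section{Approximation over the adeles}\label{secadele}

\subsection{Proof of Theorem \ref{variance}}
The expression $a\log(2+b/a)$ increases with both $a>0$ and $b>0$. Splitting $f$ into its positive and negative parts, we may therefore assume that $f\geq0$. Choose non-negative test functions $f_n$ converging to $f$ in both $L^1$ and $L^2$. Then $\Theta_{f_n}\to\Theta_f$ in $L^1(\Omega\times\A/K)$, hence almost everywhere along a subsequence. By Fatou's lemma it suffices to treat a test function $f\geq0$.

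The function $\Phi(z)=\int_{\A}f(y)f(y+z)\,dy$ is again a non-negative test function. Put
\[
a=\Phi(0)=\|f\|_2^2,\qquad b=\int_{\A}\Phi=\|f\|_1^2,
\]
and for $\tau\in\Gamma$ put
\[
P(\tau)=\Big\langle\sum_{x\in K^{\times}}\Phi(tx)\Big\rangle(\tau),\qquad D(\tau)=P(\tau)-\frac b{\tau}.
\]
The mean of $\Theta_f(t,\cdot)$ is $|t|^{-1}\int f$, and unfolding gives
\[
\int_{\A/K}\Theta_f(t,\alpha)^2d\alpha=\sum_{x\in K}\int_{\A}f(t\alpha)f(t\alpha+tx)\,d\alpha=\frac1{|t|}\sum_{x\in K}\Phi(tx).
\]
Therefore
\begin{equation}\label{two}
\tau\langle V_f\rangle(\tau)=a+D(\tau),\qquad D(\tau)\geq-\frac b{\tau}.
\end{equation}
The following claim is the adelic form of Lemma \ref{sign}.

\medskip
\textsc{Claim 3}: For $0<s\leq s_K$ we have $\int_{\Gamma}D(\tau)\tau^sd^{\times}\tau\leq0$.

\textsc{Proof of Claim 3}: For $\operatorname{Re}s>1$ consider Tate's zeta integral
\[
Z(s)=\int_{\A^{\times}}\Phi(t)|t|^sd^{\times}t=\int_{\Gamma}P(\tau)\tau^sd^{\times}\tau.
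\]
We compute its continuation in two ways. First,
\[
Z(s)=\int_{\tau\leq1}D(\tau)\tau^sd^{\times}\tau+\int_{\tau>1}P(\tau)\tau^sd^{\times}\tau+b\int_{\tau\leq1}\tau^{s-1}d^{\times}\tau.
\]
By F2 the first two integrals converge absolutely and are holomorphic for $\operatorname{Re}s>0$. The third equals $1/(s-1)$ for number fields and $1/(1-q^{1-s})$ for function fields. In either case, the value of this expression at a real $s<1$ is $-\int_{\tau>1}\tau^{s-1}d^{\times}\tau$. Hence
\[
Z(s)=\int_{\Gamma}D(\tau)\tau^sd^{\times}\tau\qquad(0<s<1).
\]
Second, write $\Phi=\Phi_S\otimes\prod_{v\notin S}\one_{{\mathcal O}_v}$. Evaluating the local integrals outside $S$ gives
\[
Z(s)=c\,\zeta_K(s)\prod_{\substack{v\in S\\ v\text{ non-archimedean}}}(1-q_v^{-s})\int_{K_S^{\times}}\Phi_S(t)|t|^sd^{\times}t,
\]
where $c>0$ accounts for the normalization of the measures. Since $\Phi_S$ is bounded and has compact support in $K_S$, the last integral converges and is holomorphic for $\operatorname{Re}s>0$. For real $s$ it is non-negative. The claim now follows from (\ref{neg}).

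\medskip
Choose $C=C(K,\Omega)$ larger than both $\exp(1/s_K)$ and $\max_{t\in\Omega}|t|$, and put
\[
T=C(2+b/a),\qquad s=1/\log T.
\]
By (\ref{two}) and Claim 3,
\begin{align*}
\int_{\tau\leq T}\langle V_f\rangle(\tau)\,\tau^{1+s}d^{\times}\tau
&\leq a\int_{\tau\leq T}\tau^sd^{\times}\tau-\int_{\tau>T}D(\tau)\tau^sd^{\times}\tau\\
&\leq a\int_{\tau\leq T}\tau^sd^{\times}\tau+b\int_{\tau>T}\tau^{s-1}d^{\times}\tau\\
&\ll_K\frac{aT^s}{s}+bT^{s-1}\ll a\log T.
\end{align*}
On $\Omega$ we have $|t|\leq T$ and $|t|^{1+s}\gg_{\Omega}1$. By F1, $\Omega$ meets each coset of $K^{\times}$ in a bounded number of points. Since $V_f\geq0$, we conclude that $\int_{\Omega}V_f\,d^{\times}t\ll_{K,\Omega}a\log T$, which is (\ref{var}). \qed

\subsection{Proof of Theorem \ref{main}}
We begin with the asymptotic formula. Put $E_0=\emptyset$. As $\vol$ has no atoms, we may insert further sets into the sequence so that $m_i=\vol(E_i\setminus E_{i-1})\leq1$ for all $i$. Fix a compact set $\Omega\subset\A^{\times}$ of positive measure, and regard $\Omega\times\A/K$ as a probability space. Let
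\[
Y_i=\#\big((E_i\setminus E_{i-1})\cap t(K+\alpha)\big),\qquad\theta=1/|t|.
\]
Theorem \ref{variance}, applied to the indicator functions of the sets $E_j\setminus E_i$, shows that the indices with $V_i\leq2^k$ satisfy the hypothesis of Lemma \ref{maximal} with $M\ll_{K,\Omega}k$. Thus the event
\[
\max_{n:V_n\leq2^k}\Big|\#\big(E_n\cap t(K+\alpha)\big)-\frac{V_n}{|t|}\Big|>2^{k/2}k^{2+\epsilon}
\]
has probability $O(k^{-1-2\epsilon})$. The first Borel-Cantelli lemma gives the formula almost everywhere on $\Omega\times\A$. It remains to cover $\A^{\times}$ by countably many sets $\Omega$ and to let $\epsilon$ run through a sequence tending to zero.

A set $E$ of infinite volume is an increasing union of sets of finite volume, so $E\cap t(K+\alpha)$ is infinite almost everywhere. If $\vol(E)<\infty$, then the number of points has finite mean $\vol(E)/|t|$ over $\alpha\in\A/K$, so it is finite almost everywhere. \qed

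\subsection{Proof of Corollary \ref{local}}
Write $\A=K_S\times\A^S$ and $\widehat{\mathcal O}=\prod_{v\notin S}{\mathcal O}_v$. The sets
\[
X_{\q}=\{z\in\A^S:\max\{0,-\ord_vz_v\}=\ord_v\q\ \text{ for all }v\notin S\}
\]
partition $\A^S$. Each $X_{\q}$ is a union of $\varphi(\q)$ cosets of $\widehat{\mathcal O}$ and is invariant under multiplication by $\widehat{\mathcal O}^{\times}$. An element $x\in K$ lies in $X_{\q}$ exactly when $\mathfrak d(x)=\q$.

The set $E=\bigcup_{\q}B_{\q}\times X_{\q}$ therefore has infinite volume. For $t\in K_S^{\times}$, $u\in\widehat{\mathcal O}^{\times}$, $\alpha\in K_S$, $o\in\widehat{\mathcal O}$ and $x\in K$ we have
\[
(t^{-1},u)\big((\alpha,o)-x\big)\in E\iff\alpha-x\in tB_{\mathfrak d(x)}.
\]
Since $K_S^{\times}\times\widehat{\mathcal O}^{\times}$ is open in $\A^{\times}$ and $K_S\times\widehat{\mathcal O}$ is open in $\A$, the first assertion follows from Theorem \ref{main} and Fubini's theorem. In particular it holds for some $t$ with $\max_{v\in S}|t_v|_v\leq1$. For star-shaped sets we then have $tB_{\q}\subset B_{\q}$, which gives the second assertion. \qed

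\section{Counting with arbitrary sets of fractions}\label{seccount}

This section proves Theorem \ref{fractions}. The task is to remove the average over real dilations from Theorem \ref{variance}, which we do by writing the indicator function of an interval as a multiplicative convolution.

For a function $w\geq0$ supported in $[-1,1]$, define on $G\times\R/\Z$
\[
Y_i(w)=\sum_{y\in ux_i+\Z}w\Big(\frac{y-\alpha}{r_i}\Big),
\]
so that $\E Y_i(w)=r_i\int w$. Since $r_i\leq\frac12$, the quantity to be estimated is $\sum_{i\leq n}Y_i(\one_{(-1,1)})$. For a finite set $I$ of indices put $Y_I(w)=\sum_{i\in I}Y_i(w)$ and $\Psi_I=2\sum_{i\in I}r_i$. Put also $w_v(y)=w(e^vy)$.

\medskip
\textsc{Claim 4}: $\displaystyle\int_0^{\infty}e^{v/2}\Var Y_I(w_v)\,dv\ll\|w\|_2^2\,\Psi_I\log(2+\Psi_I)$.

\textsc{Proof of Claim 4}: Take $K=\Q$, write $\A=\R\times\A_{\rm fin}$, and identify $\A_{\rm fin}/\widehat{\Z}$ with $\Q/\Z$. The set $(-1,0]\times\widehat{\Z}$ is a fundamental domain for $\A/\Q$. Put $f(z)=w(z_{\infty}/r_i)$ if $z_{\rm fin}\in x_i+\widehat{\Z}$ for some $i\in I$, and $f(z)=0$ otherwise. This is well defined because the $x_i$ are distinct. We have $\|f\|_2^2=\frac12\Psi_I\|w\|_2^2$. The support of $f$ has volume at most $\Psi_I$, so $\|f\|_1^2\leq\Psi_I\|f\|_2^2$. Moreover
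\[
\Theta_f\big((e^v,u^{-1}),(-\alpha,o)\big)=Y_I(w_v)(u,\alpha)\qquad(o\in\widehat{\Z}).
\]
Theorem \ref{variance} with $\Omega=[1,e]\times G$ now gives
\[
\int_0^1\Var Y_I(w_v)\,dv\ll\|w\|_2^2\,\Psi_I\log(2+\Psi_I).
\]
Apply this to $w_j$ for $j=0,1,2,\ldots$, note that $\|w_j\|_2^2=e^{-j}\|w\|_2^2$, and sum with the weights $e^{j/2}$.

\medskip
\textsc{Proof of Theorem \ref{fractions}}: Let $\kappa(v)=(\pi v)^{-1/2}$ for $v>0$ and $\kappa(v)=0$ otherwise, so that $\kappa*\kappa=\one_{(0,\infty)}$. Fix $k\in\N$ and put $\kappa_k=\min\{\kappa,2^k\}$. For $y\neq0$ define
\[
w(y)=\kappa_k\Big(\log\frac1{|y|}\Big),\qquad
\eta(y)=\int_0^{\infty}w_v(y)\kappa_k(v)\,dv=(\kappa_k*\kappa_k)\Big(\log\frac1{|y|}\Big),
\]
and let $w(0)=\eta(0)=0$. Then $0\leq\eta\leq\one_{(-1,1)}$, and
\[
\theta:=\frac12\int_{\R}\eta=\Big(\int_0^{\infty}\kappa_k(v)e^{-v}dv\Big)^2=1-O(2^{-k}).
\]
Both $\|w\|_2^2$ and $\int_0^{\infty}\kappa_k(v)^2e^{-v/2}dv$ are $O(k)$. If $\Psi_I\leq2^k$, the Cauchy-Schwarz inequality and Claim 4 give
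\[
\Var Y_I(\eta)\leq\int_0^{\infty}\kappa_k(v)^2e^{-v/2}dv\int_0^{\infty}e^{v/2}\Var Y_I(w_v)\,dv\ll k^3\Psi_I.
\]
Apply Lemma \ref{maximal} with $m_i=2r_i$. Outside an event of probability $O(k^{-1-2\epsilon})$ we obtain
\[
\max_{n:\Psi_n\leq2^k}\Big|\sum_{i\leq n}Y_i(\eta)-\theta\Psi_n\Big|\leq2^{k/2}k^{3+\epsilon}.
\]
In this range $\theta\Psi_n=\Psi_n+O(1)$. Finally, the sum of the non-negative variables $Y_i(\one_{(-1,1)}-\eta)$ over all $i$ with $\Psi_i\leq2^k$ has mean at most $(1-\theta)2^k=O(1)$. So it exceeds $k^2$ with probability $O(k^{-2})$. The first Borel-Cantelli lemma completes the proof. \qed

\section{Lower bounds for the variance}\label{seclower}

Let $c_q(n)$ denote Ramanujan's sum, that is, the sum of $e^{2\pi ian/q}$ over the reduced residues $a$ modulo $q$.

\subsection{Sharpness of Theorem \ref{variance}}\label{signed}
Take $K=\Q$ and $\Omega=[1,2]\times G$. Let $f(z)=\mu(m)/\varphi(m)$ if $|z_{\infty}|\leq\frac18$ and $z_{\rm fin}$ has order $m\leq M$ in $\A_{\rm fin}/\widehat{\Z}$, and let $f(z)=0$ otherwise. Then $\|f\|_1\asymp M$ and $\|f\|_2^2\asymp\log M$, so the right side of (\ref{var}) is $\asymp(\log M)^2$. For $t\in\Omega$ the function $\Theta_f(t,\cdot)$ descends to $\R/\Z$. Since $c_m(1)=\mu(m)$, its first Fourier coefficient is
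\[
\frac1{\pi}\sin\Big(\frac{\pi}{4t_{\infty}}\Big)\sum_{m\leq M}\frac{\mu(m)^2}{\varphi(m)}\asymp\log M.
\]
Hence the left side of (\ref{var}) is also $\gg(\log M)^2$.

\subsection{Proof of Theorem \ref{lower}}
Let $y$ be a large integer, and call a positive integer \emph{smooth} if it has no prime factor exceeding $y$. Put $\Pi=\prod_{p\leq y}p\leq4^y$. Let $p_j$ be the $j$-th prime, and let $\chi$ be the completely multiplicative function with $\chi(p_j)=e^{2\pi ij/3}$ for $p_j\leq y$ and $\chi(p)=0$ for $p>y$. For $\xi\in\R$ put
\[
z_p=\chi(p)p^{-1/2+i\xi},\qquad\gamma(\xi)=\prod_{p\leq y}\frac{1-\overline{z_p}}{1-z_p},
\]
so that $|\gamma(\xi)|=1$. All implied constants below are absolute.

\medskip
\textsc{Claim 5}: $\gamma(\xi)=\gamma(0)+O(|\xi|)$.

\textsc{Proof of Claim 5}: We may assume that $|\xi|\leq1$. We have
\[
\gamma(\xi)=\exp\Big(2i\operatorname{Im}\sum_{m\geq1}\sum_{p\leq y}\frac{z_p^m}{m}\Big),
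\]
and the derivative of the double sum is $i\sum_m\sum_pz_p^m\log p$. The terms with $m\geq3$ contribute $O(1)$ by absolute convergence. For $m=1,2$ the partial sums of $\chi(p_j)^m$ are bounded, and $x^{-m/2+im\xi}\log x$ has uniformly bounded variation on $[2,\infty)$. So these terms are $O(1)$ by partial summation.

\medskip
\textsc{Claim 6}: If $q$ is smooth and divisible by $\Pi$, then
\[
\sum_{n=1}^{\infty}\chi(n)n^{-1/2+i\xi}c_q(n)=\chi(q)q^{1/2+i\xi}\gamma(\xi).
\]

\textsc{Proof of Claim 6}: The series converges absolutely and is a product of factors indexed by $p\leq y$. Let $p^a$ be the exact power of $p$ dividing $q$, so that $a\geq1$. The sum $c_{p^a}(n)$ equals $0$, $-p^{a-1}$ or $\varphi(p^a)$ according as $\ord_pn$ is less than, equal to or greater than $a-1$. As $pz_p\overline{z_p}=1$, the factor at $p$ is
\[
-p^{a-1}z_p^{a-1}+\frac{\varphi(p^a)z_p^a}{1-z_p}=(pz_p)^{a-1}\frac{pz_p-1}{1-z_p}=(pz_p)^a\,\frac{1-\overline{z_p}}{1-z_p}.
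\]
Multiplying these factors proves the claim.

\medskip
\textsc{Proof of Theorem \ref{lower}}: Let $b_k$ be the number of smooth integers in $[2^k,2^{k+1})$. Doubling shows that $b_k$ is non-decreasing, and clearly $1\leq b_k\leq(k+1)^y$. There is a multiple $k$ of $3y$ such that
\begin{equation}\label{doubling}
3y\leq k\leq3y^3,\qquad b_{k+3y}\leq2b_k.
\end{equation}
Otherwise we would have $2^{y^2}\leq(3y^3+3y+1)^y$, which is false for large $y$. Every odd integer up to $y$ is the odd part of a smooth integer in $[2^k,2^{k+1})$, so $b_k\geq y/2$. Put $N=2^{k+1}\Pi$ and
\[
{\mathcal Q}=\{\Pi m:m\text{ smooth},\ 2^k\leq m<2^{k+1}\}\subset[N/2,N).
\]

Fix an infinitely differentiable function $w:\R\to[0,1]$ which is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. Write $w(v)=\int g(\xi)e^{i\xi v}d\xi$ with $g$ rapidly decreasing. For an integer $J\geq2$ put $\ell=J\log2$ and
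\[
a_n=\chi(n)n^{-1/2}\,w\Big(\frac{\log(n/N)}{\ell}\Big).
\]
By Claims 5 and 6, every $q\in{\mathcal Q}$ satisfies
\begin{align*}
\sum_na_nc_q(n)&=\chi(q)q^{1/2}\int g(\xi)(q/N)^{i\xi/\ell}\gamma(\xi/\ell)\,d\xi\\
&=\chi(q)q^{1/2}\big(\gamma(0)+O(1/J)\big).
\end{align*}
We fix $J$ to be an absolute constant so large that these sums have modulus at least $\frac12q^{1/2}$, and we assume that $y>J$. There is a set ${\mathcal R}\subset{\mathcal Q}$ of cardinality $R\geq b_k/4$ for which all these sums lie in one closed quadrant of the complex plane. Writing $F(n)=\sum_{q\in{\mathcal R}}c_q(n)$, we get
\[
\Big|\sum_na_nF(n)\Big|\gg RN^{1/2}.
\]
The sequence $a_n$ is supported on smooth integers in $(2^{-J}N,2^JN)$, and $2^JN\leq2^{k+3y}$. By (\ref{doubling}) its support has $O(R)$ elements, so $\sum_n|a_n|^2\ll R/N$. The Cauchy-Schwarz inequality now gives
\begin{equation}\label{large}
\sum_{1\leq n\leq2^JN}|F(n)|^2\gg RN^2.
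\end{equation}

Put $r=2^{-J-2}/N$. Let $\psi(q)=rq$ for $q\in{\mathcal R}$ and $\psi(q)=0$ otherwise; then $\psi\leq\frac12$. For $n\geq1$ the $n$-th Fourier coefficient of $\sum_q\one_{{\mathcal E}_q(t\psi)}$ is
\[
F(n)\,\frac{\sin(2\pi ntr)}{\pi n}.
\]
The second factor is $\gg1/N$ when $n\leq2^JN$ and $\frac12\leq t\leq1$. By Parseval's identity and (\ref{large}), the variance is $\gg R$.

On the other hand, Mertens' theorem gives $\varphi(q)/q=\prod_{p\leq y}(1-1/p)\asymp1/\log y$ for $q\in{\mathcal R}$. Hence $\Psi\asymp R/\log y$, which tends to infinity with $y$ because $R\geq y/8$. Since $R\leq(3y^3+1)^y$, we have $\log\log\Psi\ll\log y$. Therefore $R\gg\Psi\log\log\Psi$, as required. \qed

\section{Further questions}

Take $\psi(n)=\frac12$ for $2\leq n\leq Q$ and $\psi(n)=0$ otherwise. Then $\Psi\asymp Q$, and an arc of length $1/Q$ around $0$ is left uncovered. So no finite value of $\Psi$ forces the union to have full measure, and \cite[Conjecture 9.1]{Li} fails. Theorem \ref{union} gives the one-dimensional case of \cite[Conjecture 9.2]{Li} with a rate which, by this example, is optimal up to a logarithm.

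\begin{question}
Is $1-h\ll1/\Psi$ in Theorem \ref{union}?
\end{question}

Theorem \ref{variance} is sharp for functions, but for sets we have not determined the exact order. Let $K=\Q$ and $\Omega=[1,2]\times G$, and consider the supremum of
\[
\frac1{\vol(E)}\int_{\Omega}V_{\one_E}(t)\,d^{\times}t
\]
over all $E$ with $0<\vol(E)\leq V$. By Theorem \ref{variance} it is $O(\log V)$ as $V\to\infty$, and by Theorem \ref{lower} it is not $o(\log\log V)$.

\begin{question}
Is this supremum $O(\log\log V)$?
\end{question}

\end{document}
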